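\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{Sharp asymptotics for the lower tail of the mass of balls under the critical $2d$ stochastic heat flow}
\author{Claude}
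\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\sZ_t^\vartheta$ be the critical two-dimensional stochastic heat flow. We prove that
\[
P\left(\log \sZ_t^\vartheta(B_r(0),B_r(a))<-x\right)=\exp\left(-\Big(\frac{3+2\sqrt2}{48}+o(1)\Big)\frac{x^3}{\log x}\right)\quad\text{as }x\to\infty,
\]
for all $\vartheta\in\R$, $t>0$, $r>0$ and $a\in\R^2$. For the flat initial condition, the constant is four times as large. The best previous estimate was an upper bound of the form $e^{-cx^2}$. We also treat balls whose radii shrink or grow like a power of $x$, and we find the exact growth rate of the negative moments.
\end{abstract}

\section{Introduction and main results}

A basic model of a randomly growing surface is the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ86}
\begin{align}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\dot{\cW},\tag{KPZ}
\end{align}
driven by a space-time white noise $\dot{\cW}$ on $[0,\infty)\times\R^d$. Formally $h=\log u$, where $u$ solves the stochastic heat equation
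\begin{align}
\partial_t u=\tfrac12\Delta u+\beta u\dot{\cW}.\label{eq:SHE}\tag{SHE}
\end{align}
For $d=1$, the solution $u$ is a positive function, and this Cole--Hopf transform can be taken as the definition of $h$ \cite{BG97}. The lower tail of the height thus measures how close $u$ can come to zero. We study this tail in the critical dimension $d=2$.

In two dimensions \eqref{eq:SHE} has to be renormalized. Let $j\in C_c^\infty(\R^2)$ be a symmetric probability density and let $j_\e(y)=\e^{-2}j(y/\e)$. One convolves the noise in space with $j_\e$ and takes
\begin{align}
\beta^2=\beta_{\vartheta,\e}^2=\frac{2\pi}{|\log\e|}+\frac{\pi\vartheta+c_j}{|\log\e|^2},\qquad\vartheta\in\R,\label{eq:beta}
\end{align}
where the explicit constant $c_j$ depends only on $j$. In this window the moments of the averaged solution converge as $\e\to0$ \cite{BC98,CSZ19,GQT21}. The fundamental solution converges in law to a random measure $\sZ_t^\vartheta(\dd y,\dd y')$ on $\R^2\times\R^2$, the \emph{critical $2d$ stochastic heat flow}. Caravenna, Sun and Zygouras \cite{CSZ23} constructed it from directed polymers, and Tsai \cite{Tsa24} proved the convergence of the mollified equation. We write $\sZ_t^\vartheta(u_0,\psi)$ for the integral of $u_0(y)\psi(y')$, identify sets with their indicators, and denote by $B_r(a)$ the open ball with center $a$ and radius $r$.

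The flow is a singular measure \cite{CSZ25}, so one can take its logarithm only after averaging. This leads to the question of how small the mass of a ball can be. Nakashima \cite{Nak25} proved that, for every $\delta<\frac23$,
\[
P\left(\log\sZ_t^\vartheta(B_r(0),B_r(a))<-x\right)\le \exp(-cx^{\delta})\quad\text{for large }x.
\]
In particular the mass is strictly positive, which Clark and Tsai \cite{CT25} showed independently. Liu and Xie \cite{LX26} then observed that a convexity property of Gaussian measures \cite{Ehr83,Che23} passes to the flow. For the flat initial condition they obtained the Gaussian bound $\exp(-cx^2)$, and the bound $\exp(Cp^2)$ for the moment of order $-p$, $p\ge1$. Their estimates are a main input in the construction of the critical $2d$ KPZ process \cite{BCC26}. To our knowledge, the Gaussian bound is the best one available, and no quantitative lower bound on this probability has been proved.

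Our main result identifies the order of the tail and its leading constant.

\begin{thm}[Sharp lower tail]\label{thm:main}
For all $\vartheta\in\R$, $t>0$, $r>0$ and $a\in\R^2$,
\begin{align}
\lim_{x\to\infty}\frac{\log x}{x^3}\log P\left(\log\sZ_t^\vartheta(B_r(0),B_r(a))<-x\right)&=-\frac{3+2\sqrt2}{48},\label{eq:main1}\\
\lim_{x\to\infty}\frac{\log x}{x^3}\log P\left(\log\sZ_t^\vartheta(1,B_r(a))<-x\right)&=-\frac{3+2\sqrt2}{12}.\label{eq:main2}
\end{align}
Each ball may be replaced by any nonnegative function in $C_c(\R^2)$ that is not identically zero.
\end{thm}

The limits do not depend on $\vartheta$, $t$, $r$ or $a$. They determine the growth of the negative moments.

\begin{thm}[Negative moments]\label{thm:moments}
For all $\vartheta\in\R$, $t>0$, $r>0$ and $a\in\R^2$,
\[
\lim_{p\to\infty}\frac{\log E\left[\sZ_t^\vartheta(B_r(0),B_r(a))^{-p}\right]}{p^{3/2}\sqrt{\log p}}=\frac{4(2-\sqrt2)}{3}.
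\]
For $\sZ_t^\vartheta(1,B_r(a))$, the limit is $\frac{2(2-\sqrt2)}{3}$.
\end{thm}

Both theorems follow from a single statement, in which the radii may depend on $x$. We set $B_\infty(a)=\R^2$.

\begin{thm}[Varying radii]\label{thm:general}
Fix $\vartheta\in\R$, $t>0$ and $a\in\R^2$. For $i=1,2$, let $r_i=r_i(x)\in(0,\infty]$ satisfy
\[
\lim_{x\to\infty}\frac{\log\min\{r_i,\sqrt x\}}{\log x}=\rho_i\in\left(-\infty,\tfrac12\right],
\]
and suppose that $\min\{\rho_1,\rho_2\}<\frac12$. Put $m_i=2(\sqrt{2-2\rho_i}-1)$ and $m=m_1+m_2>0$. Then
\[
\lim_{x\to\infty}\frac{\log x}{x^3}\log P\left(\log\sZ_t^\vartheta(B_{r_1}(0),B_{r_2}(a))<-x\right)=-\frac1{3m^2}.
\]
\end{thm}

\begin{rem}\label{rem:LD}
Le Doussal \cite{LD26} recently studied a different regime, the weak-disorder limit $\vartheta\to-\infty$ at fixed $x$. He argues by diagrams that large deviations then have speed $|\vartheta|/4\pi$ and a rate function $\phi_0$ given by a deterministic control problem. For flat initial data and a compactly supported test function, he constructs a collapsing control which shows that $\phi_0(-x)\le(\frac{4\pi}3+o(1))x^3/(\log x)^2$, and he conjectures that this is sharp. The same collapse underlies Theorem \ref{thm:main}. At fixed $\vartheta$, however, the effective strength of the noise changes along the collapse, and this alters both the power of $\log x$ and the constant. Our method also proves his conjecture for test functions that are bounded away from zero on some ball; see Remark \ref{rem:LDproof}.
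\end{rem}

\section{Preliminaries}\label{sec:prel}

Here we fix notation, quote the known results that we need, and prove three lemmas. The law of $\sZ^\vartheta_t$ does not depend on $j$, so we take $j$ supported in $B_{1/2}(0)$. Then $J_\e=j_\e*j_\e$ is a probability density supported in $B_\e(0)$. Let $p_t(y)=(2\pi t)^{-1}e^{-|y|^2/2t}$ and $P_tf=p_t*f$. The symbols $P,E$ refer to the noise, and $\bP,\bE$ to random paths independent of it. Under $\bP_y$, the path $\omega$ is a Brownian motion started at $y$.

Write $\beta=\beta_{\vartheta,\e}$. For a continuous path $\omega$, let
\begin{align}
\cE_{s,t}(\omega)=\exp\left(\beta\int_s^t\!\!\int_{\R^2}j_\e(\omega_u-y)\,\cW(\dd u,\dd y)-\frac{\beta^2}2\int_s^t\!\!\int_{\R^2}j_\e(\omega_u-y)^2\,\dd y\,\dd u\right).\label{eq:weight}
\end{align}
We always use jointly measurable versions of such families of random variables. We have
\begin{align}
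E[\cE_{s,t}(\omega)]=1,\qquad \Cov(\cE_{s,t}(\omega),\cE_{s,t}(\omega'))=e^{\beta^2\int_s^tJ_\e(\omega_u-\omega'_u)\dd u}-1\ge0.\label{eq:cov}
\end{align}
By the Feynman--Kac formula, the mollified solution with initial condition $u_0$, tested against $\psi$, is
\[
Z_t^\e(u_0,\psi)=\int_{\R^2}u_0(y)\,\bE_y\left[\cE_{0,t}(\omega)\psi(\omega_t)\right]\dd y.
\]
With $\gamma_{\mathrm E}$ denoting Euler's constant, set
\[
G_\vartheta(\tau)=\int_0^\infty\frac{s\tau^{s-1}e^{(\vartheta-\gamma_{\mathrm E})s}}{\Gamma(s+1)}\dd s .
\]
The function $\tau G_\vartheta(\tau)$ is increasing, hence bounded on bounded intervals. Moreover,
\begin{align}
g_\vartheta(\tau):=4\pi\int_0^\tau G_\vartheta(u)\dd u=4\pi\int_0^\infty\frac{\tau^se^{(\vartheta-\gamma_{\mathrm E})s}}{\Gamma(s+1)}\dd s\sim\frac{4\pi}{\log(1/\tau)}\quad\text{as }\tau\to0.\label{eq:g}
\end{align}

The next proposition contains all that we use about the flow. The parameter $\theta$ of \cite{Tsa24} is $\vartheta-\gamma_{\mathrm E}$.

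\begin{prop}\label{prop:known}
Let $\vartheta\in\R$ and $t>0$.
\begin{itemize}
\item[\rm(i)] {\rm\cite{Tsa24}} As $\e\to0$, the random measure $Z_t^\e$ converges in law to $\sZ_t^\vartheta$ in the vague topology. Both have mean $p_t(y'-y)\dd y\,\dd y'$.
\item[\rm(ii)] {\rm\cite{BC98,GQT21}} For $u_0,\psi\in L^2(\R^2)$, the variance of $Z^\e_t(u_0,\psi)$ converges to
\[
4\pi\iint_{0<u<v<t}\dd u\,\dd v\iint\dd y\,\dd y'\,(P_uu_0(y))^2\,G_\vartheta(v-u)\,p_{\frac{v-u}2}(y'-y)\,(P_{t-v}\psi(y'))^2 .
\]
\item[\rm(iii)] {\rm\cite[Theorem 1.1]{GQT21}} There is $C_\vartheta<\infty$ such that, for $t\le1$ and $u_0,\psi\in L^2(\R^2)$,
\[
\lim_{\e\to0}E\left[Z_t^\e(u_0,\psi)^4\right]\le C_\vartheta\|u_0\|_2^4\|\psi\|_2^4 .
\]
\end{itemize}
\end{prop}

Part (iii) holds because the limit is a matrix element of a semigroup on $L^2(\R^8)$ whose norm is bounded for $t\le1$. If $r_1$ or $r_2$ is finite, the indicator of $B_{r_1}(0)\times B_{r_2}(a)$ can be approximated in $L^1(p_t(y'-y)\dd y\,\dd y')$ by functions in $C_c(\R^4)$. Hence (i) gives
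\begin{align}
Z_t^\e(B_{r_1}(0),B_{r_2}(a))\Rightarrow\sZ_t^\vartheta(B_{r_1}(0),B_{r_2}(a)).\label{eq:conv}
\end{align}

We need a form of (ii) that can be applied to paths with a drift. For independent Brownian motions $\omega,\omega'$, the midpoint $\frac12(\omega+\omega')$ and the difference $\sD=\omega-\omega'$ are independent, with transition densities $p_{s/2}$ and $p_{2s}$. The corresponding change of starting points has Jacobian one. Define
\begin{align*}
M^\vartheta_\e(\tau,z,z')&=\bE\left[e^{\beta^2\int_0^\tau J_\e(\sD_s)\dd s}\,\middle|\,\sD_0=z,\ \sD_\tau=z'\right],\\
\mathcal U^\vartheta_\e(\dd\tau,\dd z,\dd z')&=\beta^2\delta_0(\dd\tau)J_\e(z)\dd z\,\delta_z(\dd z')\\
&\quad+\beta^4J_\e(z)J_\e(z')p_{2\tau}(z'-z)M^\vartheta_\e(\tau,z,z')\,\dd\tau\,\dd z\,\dd z',
\end{align*}
and let $U_\e^\vartheta(\dd\tau)$ be the first marginal of $\mathcal U_\e^\vartheta$. Every continuous function $F$ satisfies
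\begin{align}
e^{\int_0^tF}-1=\int_0^tF(u)\dd u+\iint_{0<u<v<t}F(u)F(v)e^{\int_u^vF}\dd u\,\dd v.\label{eq:firstlast}
\end{align}
With the Markov property this gives, for $f_1,f_2\ge0$,
\begin{multline}
\int f_1(y)\,\bE\left[\big(e^{\beta^2\int_0^tJ_\e(\sD_s)\dd s}-1\big)f_2(\sD_t)\,\middle|\,\sD_0=y\right]\dd y\\
=\int_{\{\tau\le t\}}\mathcal U_\e^\vartheta(\dd\tau,\dd z,\dd z')\int_0^{t-\tau}P_{2u}f_1(z)\,P_{2(t-\tau-u)}f_2(z')\,\dd u.\label{eq:relative}
\end{multline}
The next lemma is essentially a restatement of Proposition \ref{prop:known}(ii); compare \cite{CSZ19}.

\begin{lem}\label{lem:U}
As $\e\to0$, the measure $U_\e^\vartheta$ converges vaguely on $[0,\infty)$ to $4\pi G_\vartheta(\tau)\dd\tau$.
\end{lem}

\begin{proof}
Put
\[
k(s)=\int_0^sp_{2+2u}(0)\,p_{2+2(s-u)}(0)\,\dd u=\frac{\log(1+s)}{8\pi^2(2+s)}.
\]
We use the identity $p_s(y)p_s(y')=p_{s/2}(\frac{y+y'}2)p_{2s}(y-y')$. By \eqref{eq:cov} and \eqref{eq:relative} with $f_1=f_2=p_2$,
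\[
\Var Z_t^\e(p_1,p_1)=(1+O(\e^2))\,p_{1+t/2}(0)\int_{[0,t]}k(t-\tau)U_\e^\vartheta(\dd\tau).
\]
By Proposition \ref{prop:known}(ii), this tends to $p_{1+t/2}(0)\int_0^tk(t-\tau)4\pi G_\vartheta(\tau)\dd\tau$ for every $t>0$. Since $k>0$ on $(0,\infty)$, the measures $U^\vartheta_\e$ stay bounded on compact sets.

Let $U$ be a vague limit point and let $\nu(t)=U([0,t])-g_\vartheta(t)$. As $k(0)=0$, we may pass to the limit and integrate by parts, which gives $\int_0^t\nu(s)k'(t-s)\dd s=0$ for all $t$. Thus $k'(0)\nu(t)=-\int_0^t\nu(s)k''(t-s)\dd s$ for almost every $t$. Since $k'(0)>0$, Gronwall's inequality and right-continuity yield $\nu=0$.
\end{proof}

Next we show that a Lipschitz drift costs at most a change of $\vartheta$. Expanding the square gives
\begin{align}
p_{2s}(w-w')\le e^{A\e}p_{2s}(w)\qquad\text{if }|w|\le2\e\text{ and }|w'|\le As.\label{eq:shift}
\end{align}

\begin{lem}\label{lem:drift}
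Fix $A>0$. The following holds for all small enough $\e$. If $\tau>0$, if $|z|,|z'|\le\e$, and if $\varphi:[0,\tau]\to\R^2$ is $A$-Lipschitz with $\varphi(0)=\varphi(\tau)=0$, then
\[
\bE\left[e^{\beta^2\int_0^\tau J_\e(\sD_s+\varphi(s))\dd s}\,\middle|\,\sD_0=z,\ \sD_\tau=z'\right]\le e^{A\e}M_\e^{\vartheta+1}(\tau,z,z').
\]
\end{lem}

\begin{proof}
Expand the exponential. With $(s_0,z_0)=(0,z)$ and $(s_{k+1},z_{k+1})=(\tau,z')$, the term of order $k$ is
\[
\frac{\beta^{2k}}{p_{2\tau}(z'-z)}\int_{s_1<\dots<s_k}\prod_{i=1}^{k+1}p_{2(s_i-s_{i-1})}\big(z_i-z_{i-1}-\varphi(s_i)+\varphi(s_{i-1})\big)\prod_{i=1}^kJ_\e(z_i)\dd z_i\,\dd s_i .
\]
By \eqref{eq:shift}, it is at most $e^{(k+1)A\e}$ times the same expression with $\varphi=0$. By \eqref{eq:beta}, we have $e^{A\e}\beta_{\vartheta,\e}^2\le\beta_{\vartheta+1,\e}^2$ for small $\e$. Now sum over $k$.
\end{proof}

The last lemma is a variant of the small deviation inequalities for convex functions due to Paouris and Valettas \cite{PV18,Val19} and to Chen \cite{Che23}. Liu and Xie \cite{LX26} first applied such inequalities to the flow. We need the sharp constant when the variance is small.

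\begin{lem}\label{lem:convex}
For $\eta,\lambda\in(0,1)$ there is $\delta>0$, independent of $\e$, with the following property. Let $\mu_1,\dots,\mu_n$ be probability measures on $C([0,t];\R^2)$ and let $W_i=\int\cE_{0,t}(\omega)\mu_i(\dd\omega)$. Let $\lambda_1,\dots,\lambda_n\ge\lambda$ have sum one. If $\Var(\sum_i\lambda_iW_i)\le\sigma^2$ with $0<\sigma\le\delta$, then for all $y\ge\sigma/\delta$,
\[
P\Big(\sum_i\lambda_i\log W_i<-y\Big)\le\exp\Big(-(1-\eta)\frac{y^2}{2\sigma^2}\Big).
\]
\end{lem}

\begin{proof}
The covariances in \eqref{eq:cov} are nonnegative, so
\begin{align}
E[W_i]=1,\qquad\Var W_i\le\sigma^2/\lambda^2,\qquad\Var\Big(\sum_i\lambda_iW_i\Big)\le\sigma^2.\label{eq:three}
\end{align}
Expand the noise in an orthonormal basis of $L^2$, and condition on the first $N$ coordinates. This preserves \eqref{eq:three}. The conditional expectation of $W_i$ is a mixture of exponentials of affine functions of these coordinates, with bounded coefficients. By H\"older's inequality, its logarithm is a finite convex function. As $N\to\infty$, the conditional expectation tends to $W_i>0$ almost surely. By Fatou's lemma, it is therefore enough to prove the bound when each $\log W_i$ is a convex function of a finite-dimensional standard Gaussian vector and \eqref{eq:three} holds.

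In that case $F=\sigma^{-1}\sum_i\lambda_i\log W_i$ is convex. Let $\mathcal N$ be a standard normal variable with distribution function $\Phi$, and set $\Lambda(u)=\inf\{y:P(F\le y)\ge\Phi(u)\}$. Then $\Lambda$ is nondecreasing, and $F$ has the law of $\Lambda(\mathcal N)$. Ehrhard's inequality \cite{Ehr83} states that $\Phi^{-1}$ of the standard Gaussian measure is concave under Minkowski convex combinations of convex sets. Applied to the sublevel sets of $F$, it shows that the epigraph $\{(u,y):\Phi(u)\le P(F\le y)\}$ of $\Lambda$ is convex. Thus $\Lambda$ is convex.

Suppose that no $\delta$ works. Then there are counterexamples $F_k$, with functions $\Lambda_k$, for which $\sigma_k\to0$ and $y_k/\sigma_k\to\infty$. Put $S_k=\sigma_k^{-1}\sum_i\lambda_i(W_i-1)$. By \eqref{eq:three} we have $E[S_k^2]\le1$. Also $F_k-S_k\to0$ in probability, because $n\le1/\lambda$, the variables $(W_i-1)/\sigma_k$ are tight, and $\log w=w-1+O((w-1)^2)$ near $w=1$. Hence $(F_k)$ is tight and the $\Lambda_k$ are locally uniformly bounded. Along a subsequence they converge pointwise to a convex nondecreasing function $\Lambda_\infty$. Then $S_k\Rightarrow\Lambda_\infty(\mathcal N)$, so $\Var\Lambda_\infty(\mathcal N)\le1$.

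Let $\theta\ge0$ be the infimum of the slopes of $\Lambda_\infty$. For an independent copy $\mathcal N'$ of $\mathcal N$,
\[
2\theta^2\le E\left[(\Lambda_\infty(\mathcal N)-\Lambda_\infty(\mathcal N'))^2\right]\le2 .
\]
So there is $u_*$ such that $\Lambda_k(u_*+1)-\Lambda_k(u_*)\le1+\frac\eta4$ for all large $k$ in the subsequence. By convexity, $\Lambda_k(u)\ge-C+(1+\frac\eta4)u$ for $u\le u_*$, with $C$ independent of $k$. Consequently, for large $k$,
\[
P\Big(F_k<-\frac{y_k}{\sigma_k}\Big)\le\Phi\Big(-\frac{y_k/\sigma_k-C}{1+\eta/4}\Big)\le\exp\Big(-(1-\eta)\frac{y_k^2}{2\sigma_k^2}\Big).
\]
This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:main}--\ref{thm:general}}

Throughout this section $L=\log x$. We always let $\e\to0$ first, then $x\to\infty$, and finally $\eta\to0$, where $\eta$ is an auxiliary parameter. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $x\to\infty$. They and the constants $C$ may depend on $\vartheta,t,a,\eta$ and the functions $r_i$, but they are uniform in all other variables.

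\subsection{Idea of the proof}

This outline is heuristic, and the proofs do not rely on it. By \eqref{eq:g}, on a short time scale $\tau$ the flow feels a noise of squared strength $4\pi/\log(1/\tau)$. A killing potential $V(s,y)$ acts on the time scale $1/V$. Forcing the noise to imitate it should therefore cost $\frac1{8\pi}\iint V^2\log V$. Consider
\[
V(s,y)=\Big(\frac{\alpha(s)}s-\frac{|y|^2}{8s^2}\Big)_+,\qquad \frac{r_1^2}{x}\ll s\lesssim1 .
\]
By Hardy's inequality, a path from $B_{r_1}(0)$ spends in kinetic energy whatever it saves through the term $|y|^2/8s^2$. So $V$ lowers the logarithm of the mass by $\int\alpha(s)\frac{\dd s}s$, at the cost $\frac13\int\alpha(s)^3\log(x/s)\frac{\dd s}s$. The best choice of $\alpha(s)$ is proportional to $(\log(x/s))^{-1/2}$. If we use both ends of the time interval and require a total decrease of $x$, the cost is $x^3/(3m^2L)$. Parabolic profiles of this kind appear in the weak noise theory of the KPZ equation \cite{MKV16}; see also Remark \ref{rem:LD}.

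For the lower bound on the probability, we produce $V$ by tilting the partition functions of many small space-time boxes. A deterministic shift of the noise would not do, since its cost diverges as $\e\to0$. Changes of measure by local functionals of the disorder are a standard tool for polymers; see \cite{Lac10} and, for the flow, \cite{BCT25}.

For the upper bound, we follow \cite{Nak25} in using the Girsanov transform to spread the paths out. Instead of disjoint tubes, we take a random curve whose law is close to the normalized profile of $V$. Its mean kinetic energy is $x/3$. The partition function of the spread paths has variance $\sigma^2\approx2m^2L/(3x)$. By Lemma \ref{lem:convex}, losing the remaining $2x/3$ costs $(2x/3)^2/(2\sigma^2)=x^3/(3m^2L)$. The variance is this small because two independent curves cross at high speed, which cuts their interaction off at the time scale $1/V$.

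\subsection{Proof of the upper bound in Theorem \ref{thm:general}}

Fix $\eta=1/n$, where $n\ge20$ is an integer. Replacing $r_i$ by $\min\{r_i,\sqrt x/L\}$ decreases the mass and does not change $\rho_i$. So we assume that $r_i\le\sqrt x/L$, and then $r_i=x^{\rho_i+o(1)}$.

We first choose the width of the family of curves. For $0<w\le\sqrt x$, let
\[
\ell(w)=\log\frac{x^2}{w^2},\qquad S(w)=\frac{m\sqrt L}{4x}\int_0^wu\sqrt{\ell(u)}\,\dd u .
\]
Then $S(\sqrt x/L)=O(1/L)$ and $S(\sqrt x)\ge mL/8$. For large $x$ we may therefore define
\[
R_s=S^{-1}\Big(\min\big\{S(r_1/2)+s,\ S(r_2/2)+t-s\big\}\Big),\qquad0\le s\le t.
\]
This Lipschitz function increases from $R_0=r_1/2$ to a maximum $R_*\in[\sqrt x/L,\sqrt x]$, and then decreases to $R_t=r_2/2$. It satisfies
\begin{align}
|\dot R_s|=\frac{4x}{mR_s\sqrt{L\,\ell(R_s)}},\qquad L\le\ell(R_s)\le CL.\label{eq:Rdot}
\end{align}
For $i=1,2$ we have
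\[
\int_{r_i/2}^{R_*}\frac{\dd w}{w\sqrt{\ell(w)}}=\sqrt{\ell(r_i/2)}-\sqrt{\ell(R_*)}=\Big(\frac{m_i}2+o(1)\Big)\sqrt L .
\]
The substitution $w=R_s$ on each interval of monotonicity thus gives
\begin{align}
\int_0^t\dot R_s^2\,\dd s=(2+o(1))x,\qquad\int_0^t\frac{\dd s}{R_s^2\,\ell(R_s)}=(1+o(1))\frac{m^2L}{8x}.\label{eq:Rint}
\end{align}
In particular, $T:=\int_0^tR_s^{-2}\dd s$ lies between $C^{-1}L^2/x$ and $CL^2/x$.

Let $Y,Y'$ be independent, with density $f(y)=\frac2\pi(1-|y|^2)_+$ on $\R^2$. We note that
\[
\bE|Y|^2=\frac13,\qquad c_0:=\|f\|_2^2=\frac4{3\pi}.
\]
Let $b$ be an independent planar Brownian bridge from $0$ to $0$ on $[0,t]$. Define
\[
\kappa_s=\frac\eta T\int_0^s\frac{\dd u}{R_u^2}\in[0,\eta],\qquad\gamma_s=\frac st\,a+R_s(Y+\kappa_sY'),\qquad X=\gamma+b.
\]
The small term $\kappa_sY'$ is what makes independent copies of $\gamma$ cross. The key estimate is the following.

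\begin{lem}\label{lem:variance}
Let $\widetilde X$ be an independent copy of $X$, and let $\sigma_\e^2=\bE\big[e^{\beta^2\int_0^tJ_\e(X_s-\widetilde X_s)\dd s}\big]-1$. Then
\[
\limsup_{\e\to0}\sigma_\e^2\le(1+o(1))\frac{2m^2L}{3x}.
\]
\end{lem}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:general}]
Write $Z^\e=Z^\e_t(B_{r_1}(0),B_{r_2}(a))$. It is the integral over $B_{r_1}(0)\times B_{r_2}(a)$ of the kernel
\[
\mathsf Z^\e(y,y')=p_t(y'-y)\,\bE_y[\cE_{0,t}(\omega)\mid\omega_t=y'].
\]
The pair $(\gamma_0,\gamma_t)=(R_0Y,\ a+R_t(Y+\eta Y'))$ takes values in this set, and its density is at most $(\eta R_0R_t)^{-2}$. Hence $Z^\e\ge(\eta R_0R_t)^2\,\bE[\mathsf Z^\e(\gamma_0,\gamma_t)]$. We apply the Cameron--Martin formula for the bridge, conditionally on $\gamma$, and obtain
\begin{align}
Z^\e\ge\frac{(\eta R_0R_t)^2}{2\pi t}\,\bE\left[\cE_{0,t}(X)\exp\Big(-\int_0^t\dot\gamma_s\cdot\dd b_s-\frac12\int_0^t|\dot\gamma_s|^2\dd s\Big)\right].\label{eq:CM}
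\end{align}
The prefactor is $e^{O(L)}$.

We have $\dot\gamma=a/t+\dot R(Y+\kappa Y')+R\dot\kappa Y'$ and $\int_0^tR_s^2\dot\kappa_s^2\,\dd s=\eta^2/T=o(x)$. By \eqref{eq:Rint}, for large $x$,
\[
\frac12\int_0^t|\dot\gamma_s|^2\dd s\le\big((|Y|+\eta)^2+o(1)\big)x\le(|Y|^2+4\eta)x.
\]
Given $\gamma$, the stochastic integral in \eqref{eq:CM} is a centered Gaussian variable with variance $O(x)$. So the event $\cG=\{\int_0^t\dot\gamma_s\cdot\dd b_s\le\eta x\}$ has probability $1-o(1)$. For $i=1,\dots,n$, set
\[
\cG_i=\cG\cap\{(i-1)\eta\le|Y|^2<i\eta\},\qquad\lambda_i=\bP(\cG_i\mid\cG),\qquad W_i=\bE[\cE_{0,t}(X)\mid\cG_i].
\]
The variable $|Y|^2$ has density $2(1-u)$ on $[0,1]$. Therefore $\lambda_i\ge\eta^2/2$ for large $x$, and $\sum_i\lambda_i\,i\eta\le\frac13+\eta+o(1)$. By \eqref{eq:CM} and the concavity of the logarithm,
\begin{align}
\log Z^\e\ge-CL+\log\sum_i\lambda_ie^{-(i+5)\eta x}W_i\ge-\Big(\frac13+7\eta\Big)x+\sum_i\lambda_i\log W_i.\label{eq:jensen}
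\end{align}

Now $\sum_i\lambda_iW_i=\bE[\cE_{0,t}(X)\mid\cG]$. By the positivity in \eqref{eq:cov}, its variance is at most $\bP(\cG)^{-2}\sigma_\e^2$. By Lemma \ref{lem:variance}, this is at most $\sigma^2:=(1+\eta)\frac{2m^2L}{3x}$ when $x$ is large and $\e$ is small. We apply Lemma \ref{lem:convex} with $\lambda=\eta^2/2$ and $y=(\frac23-7\eta)x$. In view of \eqref{eq:jensen},
\[
P(Z^\e<e^{-x})\le\exp\left(-\frac{1-\eta}{1+\eta}\Big(\frac23-7\eta\Big)^2\frac{3x^3}{4m^2L}\right).
\]
The set $(-\infty,e^{-x})$ is open, so by \eqref{eq:conv} the same bound holds for $\sZ_t^\vartheta(B_{r_1}(0),B_{r_2}(a))$. It remains to let $x\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:variance}]
In law, $X-\widetilde X=\bar\gamma+\sqrt2\,b$, where $\bar\gamma_s=R_s(\bar Y+\kappa_s\bar Y')$. Here $\bar Y,\bar Y',b$ are independent, and $\bar Y,\bar Y'$ have the density $f*f\le c_0$. The curve $\bar\gamma$ is $A$-Lipschitz for a deterministic $A=A(x)$. We apply \eqref{eq:firstlast} to $F(s)=\beta^2J_\e(X_s-\widetilde X_s)$. The density of $X_u-\widetilde X_u$ is at most $c_0R_u^{-2}$. Hence the single integral has mean at most $\beta^2c_0T$, which vanishes as $\e\to0$.

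We turn to the double integral. For $0<u<v<t$, the joint density of $X_u-\widetilde X_u$ and $X_v-\widetilde X_v$ is
\[
q_{u,v}(z,z')=4\pi t\,\bE\left[p_{2u}(z-\bar\gamma_u)\,p_{2(v-u)}(z'-z-\bar\gamma_v+\bar\gamma_u)\,p_{2(t-v)}(z'-\bar\gamma_v)\right].
\]
Condition on $\bar\gamma$ and on the two values $z,z'$. On $[u,v]$, the process $X-\widetilde X$ is then a bridge of $\sD$ from $z$ to $z'$, plus a $2A$-Lipschitz curve that vanishes at $u$ and $v$. By Lemma \ref{lem:drift}, the mean of the double integral is at most
\begin{align}
e^{2A\e}\beta_{\vartheta+1,\e}^4\iint_{0<u<v<t}\dd u\,\dd v\iint\dd z\,\dd z'\,J_\e(z)J_\e(z')\,q_{u,v}(z,z')\,M_\e^{\vartheta+1}(v-u,z,z').\label{eq:double}
\end{align}
Put $\tau_u=R_u^2L^6/x^2\le L^6/x$. By \eqref{eq:Rdot}, the derivative of $R^2$ is $O(x/L)$. Hence
\begin{align}
R_v^2=(1+o(1))R_u^2\qquad\text{for }0\le v-u\le\tau_u.\label{eq:slow}
\end{align}
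We now bound $q_{u,v}(z,z')$ for $|z|,|z'|\le\e$ in two ways.

Suppose first that $v-u\le\tau_u$. We bound the middle factor of $q_{u,v}$ by \eqref{eq:shift}, and then integrate over $\bar Y$ with $\bar Y'$ fixed. For any $w,w'\in\R^2$,
\[
\int p_{2u}(w-R_uy)\,p_{2(t-v)}(w'-R_vy)\,\dd y\le\frac1{4\pi\,(uR_v^2+(t-v)R_u^2)}.
\]
Together with \eqref{eq:slow}, this gives
\begin{align}
q_{u,v}(z,z')\le e^{A\e}\,p_{2(v-u)}(z'-z)\,\frac{(1+o(1))c_0}{R_u^2}.\label{eq:near}
\end{align}

Suppose next that $v-u>\tau_u$. The linear map $(\bar Y,\bar Y')\mapsto(\bar\gamma_u,\bar\gamma_v)$ has Jacobian $R_u^2R_v^2(\kappa_v-\kappa_u)^2$. Adding the independent bridge does not increase the supremum of a density. Also $8\pi(v-u)p_{2(v-u)}(z'-z)\ge1$ for small $\e$, because $\inf_u\tau_u>0$. Hence
\begin{align}
q_{u,v}(z,z')\le p_{2(v-u)}(z'-z)\,\frac{8\pi c_0^2\,(v-u)}{R_u^2R_v^2(\kappa_v-\kappa_u)^2}.\label{eq:far}
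\end{align}

Insert \eqref{eq:near} and \eqref{eq:far} in \eqref{eq:double} and put $\tau=v-u$. The result is an integral against $\dd u\,U_\e^{\vartheta+1}(\dd\tau)$. For fixed $x$, the integrand is bounded, and it is piecewise continuous in $\tau$. The limit measure in Lemma \ref{lem:U} has no atoms. That lemma, dominated convergence and the boundedness of $\tau G_{\vartheta+1}(\tau)$ therefore give
\[
\limsup_{\e\to0}\sigma_\e^2\le\int_0^t\frac{\dd u}{R_u^2}\left((1+o(1))c_0\,g_{\vartheta+1}(\tau_u)+C\int_{(u+\tau_u)\wedge t}^t\frac{\dd v}{R_v^2(\kappa_v-\kappa_u)^2}\right).
\]
The inner integral vanishes if $u+\tau_u\ge t$. Otherwise we use $R_v^{-2}\dd v=(T/\eta)\dd\kappa_v$ and \eqref{eq:slow} to bound it by
\[
\frac T{\eta(\kappa_{u+\tau_u}-\kappa_u)}\le\frac{2T^2R_u^2}{\eta^2\tau_u}=O(L^{-2}).
\]
By \eqref{eq:g}, we have $g_{\vartheta+1}(\tau_u)=(4\pi+o(1))/\ell(R_u)$, which is of order $L^{-1}$. So the second term is negligible, and \eqref{eq:Rint} yields
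\[
\limsup_{\e\to0}\sigma_\e^2\le(1+o(1))\,4\pi c_0\,\frac{m^2L}{8x}=(1+o(1))\frac{2m^2L}{3x}.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:LDproof}
A simpler form of this argument proves the conjecture mentioned in Remark \ref{rem:LD}, which is \cite[(1.18)]{LD26}. Let $\psi$ be bounded and compactly supported, with $\psi\ge c1_{B_r(a)}$ for some $c,r>0$. For flat initial data, $\phi_0(-x)$ is the infimum of $\frac12\|\varrho\|_2^2$ over those $\varrho\in L^2([0,t]\times\R^2)$ for which
\[
\int\psi(y)\,\bE_y\Big[\exp\int_0^t\varrho(t-s,\omega_s)\dd s\Big]\dd y=e^{-x}.
\]
Take $R_s^2=r^2+8xs/L$, so that $\int_0^tR_s^{-2}\dd s\sim L^2/(8x)$ and $\int_0^t\dot R_s^2\dd s\sim2x$. Consider the path $a+R_sY+\omega_s$, where $\omega$ has law $\bP_0$. Its density at time $s$ has squared $L^2$ norm at most $c_0R_s^{-2}$. The Girsanov formula, Jensen's inequality and the Cauchy--Schwarz inequality give
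\[
-x\ge-C-\frac16\int_0^t\dot R_s^2\dd s-\|\varrho\|_2\Big(c_0\int_0^tR_s^{-2}\dd s\Big)^{1/2}.
\]
Hence $\phi_0(-x)\ge(\frac{4\pi}3-o(1))x^3/L^2$, which matches the upper bound in \cite{LD26}.
\end{rem}

\subsection{Proof of the lower bound in Theorem \ref{thm:general}}

Fix $\eta\in(0,1)$. We build the change of measure from the following random variables, one for each box. We write $|Q|$ for the area of $Q$.

\begin{lem}\label{lem:box}
There are $K\ge1$ and $\tau_*\in(0,1)$ with the following property. Let $0<\tau\le\tau_*$ and $Q=[0,K\sqrt\tau)^2$, and let $\e$ be small enough, depending on $\tau$. Then there is a random variable $\chi$, measurable with respect to the noise in $[0,\tau]\times Q$, such that
\begin{itemize}
\item[\rm(a)] $E[\chi]=0$, \ $E[\chi^2]\le\frac{1+\eta}{4\pi}K^2\log\frac1\tau$, \ and \ $|\chi|\le K^2(\log\frac1\tau)^2$;
\item[\rm(b)] $E[\chi\,\cE_{0,\tau}(\omega)]\ge0$ for every continuous path $\omega$;
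\item[\rm(c)] $E[\chi\,Z^\e_\tau(Q,Q)]\ge|Q|$.
\end{itemize}
\end{lem}

The law of the noise is invariant under translations and time reversal, so we may assume that $\rho_1<\frac12$. Set
\[
h=\frac1{xL^2},\qquad s_0=\frac{Lr_1^2}x=x^{2\rho_1-1+o(1)},\qquad s_k=(1+h)^ks_0,\qquad\tau_k=s_{k+1}-s_k=hs_k,
\]
and let $N$ be the largest integer with $s_N\le t/3$. For $0\le k<N$, define
\[
\alpha_k=\frac{(1+\eta)x}{m\sqrt{L\log(x/s_k)}},\qquad V_k(y)=\frac1{s_k}\Big(\alpha_k-\frac{|y|^2}{8s_k}\Big)_+ .
\]
Uniformly in $k$, the quantity $\log(1/\tau_k)=(1+o(1))\log(x/s_k)$ is of order $L$, and $\alpha_k$ is of order $x/L$. Comparison with an integral gives
\begin{align}
\sum_{k<N}\frac h{\sqrt{\log(x/s_k)}}=(1+o(1))\int_{s_0}^{t/3}\frac{\dd s}{s\sqrt{\log(x/s)}}=(m_1+o(1))\sqrt L.\label{eq:sum}
\end{align}

Let $Q_k=[0,K\sqrt{\tau_k})^2$, and let $\chi_k$ be given by Lemma \ref{lem:box} with $\tau=\tau_k$. For $u\in Q_k$, let $\mathcal T_k(u)$ be the tiling of $\R^2$ by the squares $Q_k+u+K\sqrt{\tau_k}\,z$, $z\in\mathbb Z^2$. For $Q\in\mathcal T_k(u)$, let $\chi_{k,Q}$ be the translate of $\chi_k$ to the box $[s_k,s_{k+1}]\times Q$, and let $V_{k,Q}=\sup_QV_k$. Define
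\begin{align}
\cD_k=\frac1{|Q_k|}\int_{Q_k}\prod_{Q\in\mathcal T_k(u)}\big(1-\tau_kV_{k,Q}\,\chi_{k,Q}\big)\,\dd u,\qquad\cD=\prod_{k<N}\cD_k.\label{eq:tilt}
\end{align}
Only finitely many factors differ from one. By (a),
\begin{align}
\tau_kV_{k,Q}\,|\chi_{k,Q}|\le Ch\alpha_kL^2=O(1/L).\label{eq:small}
\end{align}
For fixed $u$, the factors are independent with mean one. Thus, for large $x$, $\cD$ is a probability density that depends only on the noise before time $t/3$. The average over $u$ prevents paths from avoiding the tilt by following the edges of the squares.

\begin{lem}\label{lem:tilt}
For large $x$, and $\e$ small enough depending on $x$,
\begin{gather}
E[\cD\log\cD]\le\big((1+\eta)^4+o(1)\big)\frac{m_1x^3}{3m^3L},\label{eq:entropy}\\
I_1:=\int_{B_{r_1}(0)}\bE_y\big[E[\cD\,\cE_{0,t/3}(\omega)]\big]\dd y\le\exp\Big(-(1+\eta)\frac{m_1}m\,x+o(x)\Big).\label{eq:mean}
\end{gather}
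\end{lem}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:general}]
Write again $Z^\e=Z^\e_t(B_{r_1}(0),B_{r_2}(a))$. We first define a tilted measure $\widehat P$, with expectation $\widehat E$.

If $\rho_2=\frac12$, then $m=m_1$, and we let $\dd\widehat P=\cD\,\dd P$. Dropping the constraint on $\omega_t$ gives $\widehat E[Z^\e]\le I_1$.

If $\rho_2<\frac12$, we repeat the construction backwards from time $t$, around the point $a$ and with $r_2$ in place of $r_1$. This gives a density $\cD'$ that depends only on the noise in $[\frac{2t}3,t]$, and a number $I_2$. They satisfy Lemma \ref{lem:tilt} with $m_2$ in place of $m_1$. We let $\dd\widehat P=\cD\cD'\dd P$. Use the Markov property at times $\frac t3$ and $\frac{2t}3$, bound the middle transition density by $p_{t/3}(0)$, and reverse the last third of the path. This gives $\widehat E[Z^\e]\le p_{t/3}(0)I_1I_2$.

In both cases, the mean of $Z^\e$ and the relative entropy satisfy
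\[
\widehat E[Z^\e]\le e^{-(1+\eta)x+o(x)},\qquad H(\widehat P\,|\,P)\le\big((1+\eta)^4+o(1)\big)\frac{x^3}{3m^2L}.
\]
By Markov's inequality, the event $\mathcal A=\{Z^\e\le e^{-x-1}\}$ has $\widehat P(\mathcal A)=1-o(1)$. The entropy inequality then gives
\[
\log P(\mathcal A)\ge-\frac{H(\widehat P\,|\,P)+\log2}{\widehat P(\mathcal A)}\ge-\big((1+\eta)^4+o(1)\big)\frac{x^3}{3m^2L}.
\]
The set $(-\infty,e^{-x-1}]$ is closed, so by \eqref{eq:conv} the bound passes to $\sZ_t^\vartheta(B_{r_1}(0),B_{r_2}(a))$. Letting $x\to\infty$ and then $\eta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tilt}]
We start with \eqref{eq:entropy}. The $\cD_k$ are independent, so their entropies add. By the convexity of $z\log z$, the entropy of $\cD_k$ is at most the average over $u$ of the entropies of the products in \eqref{eq:tilt}. Each of these is a sum over squares. Since $(1-z)\log(1-z)=-z+\frac12z^2+O(|z|^3)$ near zero, \eqref{eq:small} and (a) give
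\[
E[\cD_k\log\cD_k]\le(1+\eta+o(1))\frac{\tau_k\log(1/\tau_k)}{8\pi}\,\sup_u\sum_{Q\in\mathcal T_k(u)}|Q|\,V_{k,Q}^2 .
\]
The function $V_k$ is a multiple of a dilation of $(1-|y|^2)_+$, and its support has radius $\sqrt{8\alpha_ks_k}$. The ratio of the side $K\sqrt{hs_k}$ to this radius is $o(1)$. The Riemann sum is therefore $(1+o(1))\int V_k^2=(1+o(1))\frac{8\pi\alpha_k^3}{3s_k}$, and
\[
E[\cD_k\log\cD_k]\le(1+\eta+o(1))\,\frac h3\,\alpha_k^3\log\frac x{s_k}.
\]
Summing over $k$ with \eqref{eq:sum} proves \eqref{eq:entropy}.

To prove \eqref{eq:mean}, fix a path $\omega$. For each $u$, the weight $\cE_{s_k,s_{k+1}}(\omega)$ is a product of independent factors of mean one, one for each square of $\mathcal T_k(u)$. Hence
\[
E[\cD_k\,\cE_{s_k,s_{k+1}}(\omega)]=\frac1{|Q_k|}\int_{Q_k}\prod_{Q\in\mathcal T_k(u)}\Big(1-\tau_kV_{k,Q}\,E[\chi_{k,Q}\,\cE_{s_k,s_{k+1}}(\omega)]\Big)\dd u.
\]
By (b) and \eqref{eq:small}, every factor lies in $[0,1]$. We keep only the factor of the square that contains $\omega_{s_k}$. When $u$ is uniform, so is the position of $\omega_{s_k}$ within this square. Using (b) once more, we get
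\begin{align}
0\le E[\cD_k\,\cE_{s_k,s_{k+1}}(\omega)]\le1-\tau_kV_k(\omega_{s_k})\,\Theta_k(\omega),\label{eq:slab}
\end{align}
where
\[
\Theta_k(\omega)=\frac1{|Q_k|}\int_{Q_k}E\big[\chi_k\,\cE_{0,\tau_k}(w+\omega_{s_k+\cdot}-\omega_{s_k})\big]\,1_{Q_k}(w+\omega_{s_{k+1}}-\omega_{s_k})\,\dd w .
\]
The functional $\Theta_k$ is nonnegative and depends only on the increments of $\omega$ in $[s_k,s_{k+1}]$. It vanishes unless $|\omega_{s_{k+1}}-\omega_{s_k}|\le K\sqrt{2\tau_k}$. By (c), its mean under Wiener measure is at least one.

Let $\Psi_k(y)=\exp(|y|^2/4s_k)$. We claim that, uniformly in $k<N$ and $y\in\R^2$,
\begin{align}
\bE\big[(1-\tau_kV_k(y)\Theta_k)\,\Psi_{k+1}(\omega_{s_{k+1}})\,\big|\,\omega_{s_k}=y\big]\le e^{-(1-o(1))h\alpha_k}\,\Psi_k(y).\label{eq:super}
\end{align}
Put $z=|y|^2/8s_k$, so that $\tau_kV_k(y)=h(\alpha_k-z)_+$. A Gaussian integration gives
\begin{align}
\frac{P_{\tau_k}\Psi_{k+1}(y)}{\Psi_k(y)}=\frac{1+h}{1+h/2}\exp\Big(-\frac{hz}{1+h/2}\Big).\label{eq:gauss}
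\end{align}
If $z\ge\alpha_k$, this proves \eqref{eq:super}, because $\alpha_k\to\infty$. Now let $z<\alpha_k$. Since $h\alpha_k\to0$, the ratio \eqref{eq:gauss} equals $1-hz+o(h\alpha_k)$. On the event $\{\Theta_k\ne0\}$,
\[
\log\frac{\Psi_{k+1}(\omega_{s_{k+1}})}{\Psi_k(y)}=O\big(h\alpha_k+\sqrt{h\alpha_k}+h\big)=o(1).
\]
So the left-hand side of \eqref{eq:super}, divided by $\Psi_k(y)$, is at most
\[
1-hz+o(h\alpha_k)-(1-o(1))h(\alpha_k-z)=1-(1-o(1))h\alpha_k .
\]
This proves the claim.

By independence, $E[\cD\,\cE_{0,t/3}(\omega)]$ is the product over $k$ of the expectations in \eqref{eq:slab}. We multiply by $\Psi_N(\omega_{s_N})\ge1$ and apply \eqref{eq:super} for $k=N-1,\dots,0$. Since $P_{s_0}\Psi_0(y)=2\exp(|y|^2/2s_0)$, we obtain
\[
I_1\le2\pi r_1^2\exp\Big(\frac{r_1^2}{2s_0}-(1-o(1))\sum_{k<N}h\alpha_k\Big).
\]
Here $r_1^2/2s_0=x/2L=o(x)$, so \eqref{eq:mean} follows from \eqref{eq:sum}.
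\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:box}]
Let $\zeta\ge0$ be the conditional expectation of $Z_\tau^\e(Q,Q)$ given the noise in $[0,\tau]\times Q$. It is given by the Feynman--Kac formula, with both spatial integrals in \eqref{eq:weight} restricted to $Q$. Hence
\[
\Var\zeta=\iint_{Q\times Q}\bE_y\otimes\bE_{y'}\left[e^{\beta^2\int_0^\tau\int_Qj_\e(\omega_s-w)j_\e(\omega'_s-w)\dd w\,\dd s}-1\,;\ \omega_\tau,\omega'_\tau\in Q\right]\dd y\,\dd y'.
\]
Let $d=\sqrt{K\tau}$ and $\e<d/2$. The integrand is nonnegative, so we get a lower bound by imposing two conditions: the midpoint $\frac12(\omega+\omega')$ stays at distance more than $d$ from $Q^c$, and $\sD=\omega-\omega'$ satisfies $|\sD_0|,|\sD_\tau|<d$. Under these conditions all four endpoints lie in $Q$. The exponent then equals $\beta^2\int_0^\tau J_\e(\sD_s)\dd s$, because only points $w$ within $\e$ of the midpoint contribute.

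The restricted integral factorizes. Let $\delta_K$ denote quantities that depend only on $K$ and vanish as $K\to\infty$. By Brownian scaling, the midpoint contributes at least $(1-\delta_K)|Q|$. The contribution of $\sD$ is given by \eqref{eq:relative} with $f_1=f_2=1_{B_d(0)}$. We have $P_{2u}1_{B_d(0)}(z)\ge1-\delta_K$ for $u\le\tau$ and $|z|\le\e$. Lemma \ref{lem:U} now gives
\[
\liminf_{\e\to0}\Var\zeta\ge(1-\delta_K)^3|Q|\lim_{\e\to0}\int_{[0,\tau]}(\tau-u)U_\e^\vartheta(\dd u)=(1-\delta_K)^3|Q|\int_0^\tau g_\vartheta(u)\dd u.
\]
Put $l=\log\frac1\tau$. By \eqref{eq:g}, the last integral is asymptotic to $4\pi\tau/l$ as $\tau\to0$. We fix $K$ so large that $(1-\delta_K)^3>(1+\eta)^{-1}$.

Next we truncate. Let $\zeta'=\min\{\zeta,l|Q|\}$. By Jensen's inequality and Proposition \ref{prop:known}(iii), for small $\e$,
\[
E[(\zeta-\zeta')^2]\le\frac{E[\zeta^4]}{l^2|Q|^2}\le\frac{C|Q|^2}{l^2}=\frac{CK^2}l\cdot\frac{\tau|Q|}l .
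\]
As $\tau\to0$, this is negligible compared with our lower bound on $\Var\zeta$. So for small $\tau$, and then small $\e$,
\begin{align}
\Var\zeta'\ge\frac{4\pi\tau|Q|}{(1+\eta)\,l}.\label{eq:varlow}
\end{align}
Define
\[
\chi=\frac{|Q|\,(\zeta'-E[\zeta'])}{\Var\zeta'}.
\]
Part (a) follows from \eqref{eq:varlow}, $|Q|=K^2\tau$ and $0\le\zeta'\le l|Q|$.

For (b), note that weighting $P$ by $\cE_{0,\tau}(\omega)$ shifts the noise by the nonnegative function $\beta j_\e(\omega_s-y)$, by the Cameron--Martin theorem. This shift multiplies each weight in the Feynman--Kac formula for $\zeta$ by a factor of at least one. It can therefore only increase $\zeta$ and $\chi$, and so $E[\chi\,\cE_{0,\tau}(\omega)]\ge E[\chi]=0$.

Finally, $\zeta'$ and $\zeta-\zeta'$ are both nondecreasing functions of $\zeta$, so their covariance is nonnegative. Thus $\Cov(\zeta',Z^\e_\tau(Q,Q))=\Cov(\zeta',\zeta)\ge\Var\zeta'$, which is (c).
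\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:moments}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For two balls of fixed radii, $\rho_1=\rho_2=0$ and $m=4(\sqrt2-1)$. For $r_1=\infty$ and fixed $r_2$, we have $m=2(\sqrt2-1)$. Since $(\sqrt2-1)^{-2}=3+2\sqrt2$, Theorem \ref{thm:general} gives \eqref{eq:main1} and \eqref{eq:main2}. By translation invariance, the centers of the balls are arbitrary. A nonzero nonnegative function in $C_c(\R^2)$ lies between positive multiples of the indicators of two balls. Such multiples only shift $x$ by a constant, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let $Z$ be either of the two masses, and let $m$ be as in the previous proof. We have
\[
\sup_{x>0}e^{px}P(\log Z<-x)\le E[Z^{-p}]\le1+\int_0^\infty pe^{px}P(\log Z<-x)\,\dd x.
\]
Write $x=u\sqrt{p\log p}$. For fixed $u>0$, Theorem \ref{thm:main} shows that, as $p\to\infty$,
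\[
\frac{px+\log P(\log Z<-x)}{p^{3/2}\sqrt{\log p}}\to u-\frac{2u^3}{3m^2}.
\]
The right-hand side has the maximum $\sqrt2\,m/3$, attained at $u=m/\sqrt2$. This gives the lower bound.

For the upper bound, fix $\eta\in(0,1)$ and let $p$ be large. The range $x\le\sqrt p$ contributes at most $e^{p^{3/2}}$ to the integral. For $x\ge p^{1/2+\eta}$, the integrand is at most $pe^{-x}$. In the remaining range, the ratio in the last display is at most $u-\frac{1-\eta}{1+2\eta}\cdot\frac{2u^3}{3m^2}$. We maximize over $u$ and let $\eta\to0$. The limit in the theorem is therefore $\sqrt2\,m/3$, which gives the two stated values.
\end{proof}

\end{document}
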